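# Energy-critical stability of harmonic maps on the hyperbolic plane under the wave map flow, and its failure for large data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every harmonic map $Q:\mathbb H^2\to\mathbb H^m$ with exponentially decaying differential is asymptotically stable under the wave map flow, for perturbations that are small only in energy. No symmetry is assumed, and $Q$ may be arbitrarily large. We also show that smallness of the energy cannot be dropped in general. This disproves the large data scattering conjecture in the form stated by Li, Ma and Zhao.

## 1. Introduction

### Previous results

Li, Ma and Zhao [LMZ] studied harmonic maps $Q:\mathbb H^2\to\mathbb H^2$ that are small and *admissible*. Admissibility includes finite energy and exponential decay of $dQ$. They proved that $H^3\times H^2$ data close to $(Q,0)$ in $H^2\times H^1$ give global wave maps converging uniformly to $Q$. Li [L1] removed the smallness of $Q$; see also the refinement indicated in [L2]. To my knowledge this is the best result without symmetry. Both [LMZ] and [L1] require smallness a full derivative above the energy, and leave the energy-critical case open.

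Lawrie, Oh and Shahshahani treated the energy-critical problem for equivariant maps [LOS1, LOS2]. They also treated small critical perturbations of constant maps on $\mathbb H^d$ for $d\ge4$ [LOS3]. On general curved $(1+2)$-dimensional spacetimes, local well-posedness is known in $H^s$ for $s>1$ [GJT].

Conjecture 1.1 of [LMZ], attributed there to Lawrie, Oh and Shahshahani, concerns the target $\mathbb H^2$. It asserts that all finite energy data agreeing with a harmonic map $Q$ outside a compact set scatter to $Q$.

### Setting

Let $\mathcal M=\mathbb R\times\mathbb H^2$, and let $r$ be the distance to a base point of $\mathbb H^2$. Distances appearing in weights are smoothed near zero. Write $\mathbb H^m=SO_0(1,m)/SO(m)$, $m\geq2$, with base point $o$ and Cartan decomposition $\mathfrak k\oplus\mathfrak p$.

A *frame* for a map $u$ is a group-valued map $G$ with $u=G\cdot o$. Put
$$G^{-1}dG=\Omega=A+\psi\in\mathfrak k\oplus\mathfrak p,\qquad D=\nabla+[A,\cdot\,].$$
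Then $\psi$ represents $du$. The wave map equation is $D^\mu\psi_\mu=0$, and its linearization is
$$L_uh:=-D^\mu D_\mu h-[[\psi^\mu,h],\psi_\mu]=0 .$$

Throughout, $Q:\mathbb H^2\to\mathbb H^m$ is harmonic and
$$|dQ|\le Ce^{-\varrho r}\quad\text{for some }C,\varrho>0. \tag{1.1}$$
This includes all admissible maps, and it does not require finite energy. Implicit constants may depend on $Q$.

The image of $Q$ is bounded. Let $G^Q$ be its frame with values in $\exp\mathfrak p$. By elliptic regularity, $\Omega^Q$ and all its derivatives are $O(e^{-\varrho r})$. Hence
$$L:=L_Q=\partial_t^2+H,\qquad H=-D^aD_a+V=-\Delta+W .$$
Here $V\ge0$, and $W$ is a first order operator whose coefficients and their derivatives are $O(e^{-\varrho r})$. By Kato's inequality, $H\ge1/4$.

Every map can be written as $u=G^Qe^f\cdot o$ with $f\in\mathfrak p$ and $|f|=\operatorname{dist}(u,Q)$. Put $f[t]=(f,\partial_tf)(t)$ and $\mathcal H^\nu=H^{1+\nu}\times H^\nu$. We call data *regular* if $f[0]\in\mathcal H^2$. This is the class used in [LMZ, L1].

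The equation for $f$ is semilinear:
$$Lf=\mathcal N,\qquad |\mathcal N|\lesssim|f|\,(|f|+|\partial f|+|\partial f|^2)\quad\text{when }|f|\le1. \tag{1.2}$$
By the classical energy method it is locally well posed in $\mathcal H^2$, with smooth dependence on the data. The $\mathcal H^2$ norm is controlled on bounded time intervals by the data and $\|(f,\partial f)\|_{L^\infty}$. The conserved relative energy is
$$E_Q=\frac12\int_{\mathbb H^2}|\partial_tu|^2+|d_xu|^2-|dQ|^2-2\langle\psi^Q,Df\rangle ,$$
where $D$ is the connection of $Q$. The last term integrates to zero if $Q$ has finite energy or $f$ has compact support. So for admissible $Q$ we have $E_Q=E(u)-E(Q)$.

### Results

**Theorem 1.** *Let $Q$ satisfy (1.1). There is $\varepsilon=\varepsilon(Q)>0$ such that all regular data with $E_Q\le\varepsilon^2$ give a global solution, $f[\cdot]\in C(\mathbb R;\mathcal H^2)$. It satisfies*
$$\sum_{n\in\mathbb Z}\ \sup_{n\le t\le n+1}\ \sup_x\ \operatorname{dist}(u(t,x),Q(x))^2<\infty, \tag{1.3}$$
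*so $u(t)\to Q$ uniformly. Moreover, there are solutions of $Lf_\pm=0$ such that $\|f[t]-f_\pm[t]\|_{H^1\times L^2}\to0$ as $t\to\pm\infty$.*

The new point is that $\varepsilon$ is independent of all higher norms. The perturbation may be arbitrarily large in $L^\infty$ and in every $H^s$ with $s>1$. Theorem 1 contains the main theorems of [LMZ] and [L1].

**Theorem 2.**

*(a) Let $Q$ satisfy (1.1) and take values in a totally geodesic subspace of codimension two. For $m=2$ this means that $Q$ is constant. For every $M$ there are smooth data, equal to $(Q,0)$ outside a compact set, and $c>0$, such that throughout the lifespan*
$$\|f(t)\|_{L^\infty}\ge M,\qquad\|f(t)\|_{L^4}\ge c .$$
*This solution neither converges uniformly to $Q$ nor scatters to $Q$.*

*(b) If $Q$ is constant and $0<\omega<1/2$, there is a smooth, regular, non-static wave map of finite energy with time period $2\pi/\omega$.*

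So Conjecture 1.1 of [LMZ] is false as stated. I do not settle the large data problem for $m=2$ and nonconstant $Q$. The equivariant conjecture of [LOS2] is not affected.

### Method

Following Tataru [Ta2], we join $Q$ to $u$ by a path of exact solutions parametrized by frequency, and estimate the linearized equation along it. We use a frame parallel along the path, as in Tao's caloric gauge [T2].

Since $\mathcal M$ is conformally flat, the flat null form estimates apply on cells of fixed size. The main difficulty is to sum over infinitely many cells without losing derivatives. We show that two factors in each nonlinear term can be measured in a weaker norm $\mathcal Z$, which is small for waves with few directions. We then prove a lossless $\ell^2$-in-time estimate for this norm.

## 2. Flat estimates

We work on $[-1,1]\times\mathbb R^2$. Let $P_k$, $k\in\mathbb Z$, be the spatial Littlewood–Paley projections. A subscript $k$ means Fourier support in $2^{k-1}\le|\xi|\le2^{k+1}$, and $k^*$ is the largest input index of a product. Let $\Pi_d$ localize to $||\tau|-|\xi||\sim2^d$, and let $\mathcal Q(f,g)=\partial^\mu f\,\partial_\mu g$.

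We use the Tao–Tataru spaces $S$ and $N$ only through the following properties. See [T1, Theorem 3] and [ST, Proposition 2.3 and §5.2]. The $S\times N$ bound is the product estimate of [T1]. Here $0<\delta<1$ is an absolute constant.

**(F1)** $\|f_k\|_S\lesssim\|\partial f_k(t_0)\|_{L^2}+\|\Box f_k\|_N$ for any $t_0$. Also $f_k$ has an extension with
$$\|\partial f_k\|_{L^\infty L^2}+\sup_d2^{d/2}\|\Pi_d\partial f_k\|_{L^2}\lesssim\|f_k\|_S .$$

**(F2)** $\|F_k\|_N\lesssim\min\big(\|F_k\|_{L^1L^2},\ \sum_d2^{-d/2}\|\Pi_dF_k\|_{L^2}\big)$. Sharp time cutoffs are bounded on $N$.

**(F3)** For $f,g$ of unit $S$ norm and $F$ of unit $N$ norm,
$$\|P_k(f_{k_1}g_{k_2})\|_S+\|P_k\mathcal Q(f_{k_1},g_{k_2})\|_N+\|P_k(f_{k_1}F_{k_2})\|_N\lesssim2^{-\delta|k-k^*|}.$$

**(F4)** For inputs of unit $S$ norm,
$$\|P_k(f_{k_1}\mathcal Q(g_{k_2},h_{k_3}))\|_N\lesssim2^{-\delta|k-k^*|}\,2^{-\delta(k_1-\min(k_2,k_3))_+}.$$

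Fix $\sigma=\delta/10$ and $\eta=\sigma/48$. In polar frequency coordinates put $|g|_p=\|\hat g(\rho\omega)\|_{L^p_\omega L^2(\rho\,d\rho)}$. The expression
$$\sup_t|\partial f(t)|_p+\int|\Box f(t)|_p\,dt$$
defines $\|f\|_{\mathcal Y}$ when $p=2$, and $\|f\|_{\mathcal Y'}$ when $p=3/2$. For $f$ of frequency $2^k$ set
$$\|f\|_{\mathcal Z}=\inf\sum_i\|f^i\|_{\mathcal Y'}^\eta\|f^i\|_{\mathcal Y}^{1-\eta},$$
with the infimum over finite decompositions $f=\sum f^i$ at the same frequency. By the Bernstein and Hölder inequalities and (F1), (F2),
$$\|f_k\|_{L^\infty}\lesssim\|f_k\|_{\mathcal Y'}\lesssim\|f_k\|_{\mathcal Z}\lesssim\|f_k\|_{\mathcal Y},\qquad\|f_k\|_{L^\infty}\lesssim\|f_k\|_S\lesssim\|f_k\|_{\mathcal Y}. \tag{2.1}$$

**Lemma 2.1.** *Let $\phi_1,\phi_2,\phi_3$ have frequency indices $k_1\le k_2\le k_3$ and unit $\mathcal Y$ norm. Let $\mathcal T$ be $f\mathcal Q(g,h)$ with these inputs in any order. Then*
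$$\|P_k\mathcal T\|_N\lesssim2^{k_2-k_1}\min(\|\phi_1\|_{\mathcal Y'},\|\phi_2\|_{\mathcal Y'})^{1/2}.$$

*Proof.* We first show that
$$\|P_l\mathcal Q(f_k,g_{k'})\|_N\lesssim2^{(k-k')_+/2}\|f_k\|_{\mathcal Y'}\|g_{k'}\|_{\mathcal Y}. \tag{2.2}$$
By Duhamel's formula and boundedness of time cutoffs, we may assume that both are free waves. By symmetry take $g=e^{it|\nabla|}g_0$.

As in [Ta1], write $f=\int_{S^1}F_\omega(t+\omega\cdot x)\,d\omega$. Then $\|F'_\omega\|_{L^{3/2}_\omega L^2}\lesssim2^{k/2}\|f\|_{\mathcal Y'}$. Let $\rho$ and $\xi$ be the frequencies of $F_\omega$ and $g_0$, and put $J=1-\omega\cdot\xi/|\xi|$. The symbol of $\mathcal Q$ has size $|\rho||\xi|J$. The output frequency map
$$(\rho,\xi)\mapsto(\tau,\zeta)=(\rho+|\xi|,\ \rho\omega+\xi)$$
has Jacobian $J$ and is injective where $J\neq0$. It satisfies $\tau^2-|\zeta|^2=2\rho|\xi|J$.

On the support of $\Pi_d$ we therefore have $J\lesssim\theta^2:=2^{d-\min(k,k')}$, and only $\theta\lesssim1$ occurs. By Plancherel's theorem,
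$$\|\Pi_d\mathcal Q(f,g)\|_{L^2}\lesssim\theta\int\|F_\omega'\|_{L^2}\,\big\|1_{J\lesssim\theta^2}|\xi|\hat g_0\big\|_{L^2}\,d\omega .$$
The last factor is $O(\|g\|_{\mathcal Y})$ in $L^\infty_\omega$ and $O(\theta^{1/2}\|g\|_{\mathcal Y})$ in $L^2_\omega$. Hence it is $O(\theta^{1/3}\|g\|_{\mathcal Y})$ in $L^3_\omega$. Multiplying by $2^{-d/2}$ and summing gives (2.2), by (F2).

Take the geometric mean of (2.2) and (F3). For unit $\mathcal Y$ norms this gives
$$\sum_l\|P_l\mathcal Q(f_k,g_{k'})\|_N\lesssim2^{(k-k')_+/4}\|f_k\|_{\mathcal Y'}^{1/2}. \tag{2.3}$$

Now let $f$ be one of $\phi_1,\phi_2$, and let $g$ be the other. We must gain $\|f\|_{\mathcal Y'}^{1/2}$. If $f$ is differentiated in $\mathcal T$, use (2.3) and (F3). Otherwise write
$$f\mathcal Q(g,\phi_3)=\mathcal Q(fg,\phi_3)-g\mathcal Q(f,\phi_3).$$
The second term has just been treated.

For the first term, use $\Box(fg)=2\mathcal Q(f,g)+f\Box g+g\Box f$. Estimate $\mathcal Q(f,g)$ by (2.2). In the remaining terms and in the data, put the factor coming from $f$ in $L^\infty_x$ by Bernstein's inequality. Then (F1) gives $\|P_l(fg)\|_S\lesssim2^{k_2-k_1}\|f\|_{\mathcal Y'}$. Take the geometric mean with (F3), sum in $l$, and apply (F3) to $\mathcal Q(P_l(fg),\phi_3)$. ∎

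For $s\ge0$ and $\mathcal X\in\{S,N,\mathcal Y,\mathcal Z\}$ define norms *centered at $s$*:
$$\|f\|_{\mathcal X_s}=\big\|2^{\sigma|k-s|}\|P_kf\|_{\mathcal X}\big\|_{\ell^2_k},\qquad\|\cdot\|_{\mathcal H_s}=\sum_{\nu=\pm\sigma}2^{-\nu s}\|\cdot\|_{\mathcal H^\nu}.$$
The norm $\mathcal H_s$ is used on both $\mathbb R^2$ and $\mathbb H^2$.

**Lemma 2.2.** *Let $0\le s_1\le s_2\le s'\le s$. Then*
$$\|fF\|_{N_s}\lesssim\|f\|_{S_{s'}}\|F\|_{N_s}. \tag{2.4}$$
*Give $w_1,w_2,w',h$ the centers $s_1,s_2,s',s$. Each of*
$$w'\mathcal Q(w_1,h),\qquad h\,\mathcal Q(w_1,w'),\qquad h\,w'\mathcal Q(w_1,w_2) \tag{2.5}$$
*has $N_s$ norm at most $C2^{-\sigma(s'-s_1)/4}$ times either of the following quantities:*

*(i) the product of the centered $S$ norms of its factors;*

*(ii) the sum, over pairs of factors, of the product of the centered $\mathcal Z$ norms of the pair and the centered $\mathcal Y$ norms of the other factors.*

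*Proof.* In (2.4), after extracting the weights, (F3) gives the dyadic coefficient $2^{-\sigma|k-k^*|-\sigma X}$, where
$$X=|k_1-s'|+|k_2-s|-|k^*-s|.$$
If $k^*\le s$ or $k^*=k_2$, then $X=|k_1-s'|+k^*-k_2$. Otherwise $k^*=k_1$ and $X\ge|k_2-s|$. Young's inequality proves (2.4).

In (2.5), decompose each factor $j$ into frequencies $k_j$. Let $s_j$ be its center and put $e_j=|k_j-s_j|$. Let $i$ be a factor with $k_i=k^*$. Let $k_u$ be the largest undifferentiated index and $k_d$ the smallest differentiated index. Put
$$X=\sum_je_j+(k_u-k_d)_+-|k^*-s|.$$
We claim that
$$X\ge s'-s_1,\qquad|k_j-s_1|\le3X\quad(j\ne i). \tag{2.6}$$

*Case 1: $k^*\le s$ or $i=h$.* Then
$$X=(k^*-k_h)+\sum_{j\ne h}e_j+(k_u-k_d)_+ .$$
In all three forms, $k_u+k^*-k_h\ge k_{w'}$ and $k_d\le k_{w_1}$. Thus $X\ge s'-s_1$. It follows that $|k_j-s_1|\le2X$ for $j\neq h$, and that $|k_h-s_1|\le3X$ if $i\ne h$.

*Case 2: $k^*>s$ and $i\ne h$.* Then
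$$X=s-s_i+\sum_{j\ne i}e_j+(k_u-k_d)_+\ge s-s' .$$
If $i=w_1$, then $X\ge s-s_1$. If not, then $k_d\le s_1+e_{w_1}$. Some undifferentiated factor $j$ has center at least $s'$, so $k_u\ge s'-e_j1_{j\ne i}$. Again $X\ge s'-s_1$. All centers are therefore within $2X$ of $s_1$, and (2.6) follows.

For the quadrilinear form, set aside an undifferentiated factor of lowest frequency, different from $i$, and multiply by it at the end using (F3). Then (F4) gives the weighted dyadic coefficient $2^{-\sigma|k-k^*|-\sigma X}$ for (i).

For (ii), take the geometric mean of (F4) and Lemma 2.1, with weight $4\eta$ on the latter. Each of the two lower inputs then contributes $\|\cdot\|_{\mathcal Y'}^\eta\|\cdot\|_{\mathcal Y}^{1-\eta}$. By multilinearity this can be replaced by its $\mathcal Z$ norm. By (2.6), the loss is at most $2^{24\eta X}=2^{\sigma X/2}$.

Finally, (2.6) gives
$$2^{-\sigma X/2}\le2^{-\sigma(s'-s_1)/4}\prod_{j\ne i}2^{-\sigma|k_j-s_1|/36}.$$
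Sum over $k_j$ for $j\ne i$, and use Young's inequality in $k_i$. ∎

## 3. Linear estimates on $\mathcal M$

### 3.1 Local energy decay

Since $H\ge1/4$, the flow of $L$ is uniformly bounded on each $\mathcal H^\nu$.

**Proposition 3.1.** *If $L\phi=0$, $\gamma>0$ and $\nu=\pm1$, then*
$$\|e^{-\gamma r}\phi[t]\|_{L^2_t\mathcal H^\nu}\lesssim\|\phi[0]\|_{\mathcal H^\nu}.$$

Estimates of this kind for admissible $Q$ appear in [L1]. We give a direct proof.

*Proof.* We may take $\gamma\le\min(\varrho/2,1/10)$. Put $M=e^{-\gamma r}$. It suffices to prove
$$\|M(H-z)^{-1}M\|_{L^2\to L^2}\lesssim|z|^{-1/2} \tag{3.1}$$
for $\operatorname{Re}z\ge1/4$ and small $\operatorname{Im}z\ne0$.

Indeed, Stone's formula then shows that the spectral measure of $\sqrt H$, multiplied by $M$ on both sides, has bounded density. Kato's theorem [K] gives
$$\|Me^{it\sqrt H}g\|_{L^2_tH^a}\lesssim\|g\|_{H^a}$$
for $a=0$. Commuting with $H$ and using elliptic regularity gives $a=\pm2$. Interpolation gives $|a|\le2$, which is enough.

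*Near the threshold.* Write $z=\frac14+\lambda^2$ with $\operatorname{Im}\lambda>0$. Let $R(\lambda)$ and $R_0(\lambda)$ be the resolvents of $H$ and $-\Delta$. The kernel of $R_0$ is
$$c\int_r^\infty e^{i\lambda y}(\cosh y-\cosh r)^{-1/2}dy .$$
So the kernel of $R_0(\lambda)-R_0(\lambda')$ is $O(|\lambda-\lambda'|\varphi_0)$, where $\varphi_0\approx(1+r)e^{-r/2}$ is the ground spherical function.

The mean of $\varphi_0(\operatorname{dist}(x,x'))$ over the circle $r(x')=r'$ is $\varphi_0(r(x))\varphi_0(r')$. Schur's test with the function $\varphi_0$ therefore shows that $MR_0(\lambda)M$ is Lipschitz in $\lambda$. By elliptic regularity, so is $K(\lambda)=M^{-1}WR_0(\lambda)M$ for bounded $\lambda$.

For imaginary $\lambda$, the diamagnetic inequality gives $|R(\lambda)g|\le R_0(\lambda)|g|$. Hence
$$(1+K)^{-1}=1-M^{-1}WRM$$
stays bounded as $\lambda\to0$ along the imaginary axis. By a Neumann series it is bounded for $|\lambda|\le2\lambda_0$, for some $\lambda_0>0$. Since $MRM=MR_0M(1+K)^{-1}$, (3.1) holds there.

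*Away from the threshold.* We use a Carleman functional in the style of [CV, D]. Let
$$(H-\tfrac14-\lambda^2-i\epsilon)\phi=g,\qquad\lambda\ge\lambda_0,\quad0<|\epsilon|\le1 .$$
In horocyclic coordinates the metric is $dy^2+e^{2y}dx^2$, and $|y|\le r$. Conjugation by $e^{y/2}$ turns $H-\frac14$ into $-D_y^2+B^*B+V$, where $B=e^{-y}D_x$. Also $[D_y,B]=-B+\kappa$, with a curvature term $\kappa=O(e^{-\varrho|y|})$.

Choose $p=C_0e^{-\gamma|y|}$ so large that $|V|,|\kappa|\le p/10$, and put $q=\min(1,p/\lambda_0)$. Let $v$ and $\tilde g$ be $\phi$ and $g$ multiplied by $\exp(y/2+\int_0^yp)$. With $v'=D_yv$,
$$v''=2pv'+(p'-p^2-\lambda^2-i\epsilon+V)v+B^*Bv-\tilde g .$$
Using $L^2(dx)$ norms, set $\mathcal G=\|v'\|^2-\|Bv\|^2+(\lambda^2+p^2)\|v\|^2$. Then
$$\mathcal G'=4p\|v'\|^2+2\|Bv\|^2+2pp'\|v\|^2+2\operatorname{Re}\langle(p'+V-i\epsilon)v-\tilde g,v'\rangle-2\operatorname{Re}\langle\kappa v,Bv\rangle .$$
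We have $|p'|\le p/10$ and $p^2/q\le q(\lambda^2+p^2)$. So Cauchy–Schwarz gives
$$\mathcal G'+q\mathcal G\ge\tfrac q2\big(\|v'\|^2+\lambda^2\|v\|^2\big)-2\|\tilde g+i\epsilon v\|\,\|v'\| .$$

Multiply by $\exp\int_0^yq$ and integrate in $y$. The exponentials of $\int p$ and $\int q$ are bounded above and below. There are no boundary terms, since $\mathcal G\in L^1$.

Pairing the original equation with $\phi$ gives $|\epsilon|\|\phi\|_2^2\le|\langle g,\phi\rangle|$ and $\|\phi\|_{H^1}^2\lesssim\lambda^2\|\phi\|_2^2+|\langle g,\phi\rangle|$. So the $\epsilon$ term is $O(\lambda|\langle g,\phi\rangle|)$. We obtain
$$\lambda\|q^{1/2}\phi\|_2\lesssim\|q^{-1/2}g\|_2,$$
which implies (3.1). ∎

### 3.2 Cells

We use two conformal maps from $\mathcal M$ to Minkowski space:

- the *cone chart* $X=-e^{-t}\hat x$, where $\hat x$ lies on the unit hyperboloid;
- the *wedge chart* $X=(y\sinh t,\ x,\ y\cosh t)$, where $(x,y)$ lies in the upper half-plane.

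In the wedge chart, $\{t=0\}$ is contained in $\{X^0=0\}$. Using an isometry of $\mathcal M$ and a translation, either chart can be centered at any point. Fix $\ell<10^{-5}$ so small that on $|X|\le10^5\ell$ both charts are within one percent of an isometry of the associated Riemannian metrics.

Let $\{x_\alpha\}$ be a maximal $\ell$-separated set in $\mathbb H^2$. Put $r_\alpha=r(x_\alpha)$ and $t_j=j\ell$ for $j\ge0$. A *cell* is a pair $c=(j,\alpha)$. Let $\chi_c$ be a uniformly smooth partition of unity on $\{t\ge0\}$, with $\chi_c$ supported within $2\ell$ of $(t_j,x_\alpha)$. Each cell has a chart $X=(X^0,X')$ and truncated cones $\Gamma_c(\tau)$:

- For $j\le50$, use the wedge chart centered at $(0,x_\alpha)$. Take $\tau=0$ and $\Gamma_c(0)=\{0\le X^0\le100\ell-|X'|\}$.
- For $j>50$, use the cone chart centered at $(t_j,x_\alpha)$. Take $\Gamma_c(\tau)=\{\tau\le X^0\le10\ell-|X'|\}$ for $-10\ell\le\tau\le-5\ell$.

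These cones lie in $\{t\ge0\}$ and contain $\operatorname{supp}\chi_c\cap\{t\ge0\}$. Let $\theta_c$ be a cutoff equal to $1$ on $|X|\le100\ell$ and supported in $|X|\le200\ell$.

Flat norms attached to $c$ are computed in its chart. Norms on subsets are restriction norms. We abbreviate $\ell^p_j\ell^q_\alpha$ to $\ell^p\ell^q$.

We use the standard local theory of linear wave systems. Sobolev norms of Cauchy data on one spacelike surface control those on any other within the domain of dependence. All constants are uniform in $c$. In particular, if $L\phi=0$, $\nu=\pm1$ and $|t-t_j|\le1$, then
$$2^{\nu k}\|P_k(\theta_c\phi)\|_{\mathcal Y}\lesssim\|\phi[t]\|_{\mathcal H^\nu(B(x_\alpha,3))}\qquad(k\in\mathbb Z). \tag{3.2}$$
This holds because $\Box(\theta_c\phi)$ is a first order expression in $\phi$. For $k<0$ one also uses compact support and Bernstein's inequality.

### 3.3 A lossless dispersive estimate

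**Lemma 3.2.** *Let $(\partial_t^2-\Delta)\phi=0$, $\gamma>0$, $\nu=\pm1$, $j>50$ and $n=t_j-t'\ge0$. Uniformly in $k$, $c$ and $x'\in\mathbb H^2$,*
$$2^{\nu k}\|P_k(\theta_c\phi)\|_{\mathcal Z}\lesssim\langle n\rangle^{-3/2}\|e^{\gamma\operatorname{dist}(\cdot,x')}\phi[t']\|_{\mathcal H^\nu}.$$

*Proof.* Take $t'=0$. By (3.2) we may assume that $n$ is large. First suppose that $\phi[0]$ has unit norm and is supported in a unit ball at distance $R$ from $x_\alpha$. We claim that, for some $\gamma_0>0$,
$$2^{\nu k}\|P_k(\theta_c\phi)\|_{\mathcal Z}\lesssim n^{-3/2}(1+R)^3e^{-R/2}+e^{-\gamma_0n}. \tag{3.3}$$
Take the center of this ball as base point. Let $\gamma_1>0$ be small.

*Low frequencies: $k\le\gamma_1n$.* By spherical inversion [He], the kernel of $(-\Delta)^ae^{it\sqrt{-\Delta}}$ is
$$c\int_{\mathbb R}e^{it\sqrt{\lambda^2+1/4}}(\lambda^2+\tfrac14)^a\varphi_\lambda(r)\,\lambda\tanh(\pi\lambda)\,d\lambda,\qquad\varphi_\lambda(r)=c'\int_{-r}^r\frac{e^{i\lambda y}\,dy}{\sqrt{\cosh r-\cosh y}} .$$
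For $|y|\le3t/4$, the phase in $\lambda$ has one critical point. It is nondegenerate and of size $O(|y|/t)$. The amplitude vanishes to second order at zero. By stationary phase, the kernel is
$$O\big(t^{-3/2}(1+r)^2\varphi_0(r)\big)\qquad\text{for }r\le3t/4 .$$
This holds for every $a$, hence for all derivatives by ellipticity. This proves (3.3) when $R\le n/2$.

For $a<-1$ the kernel is $O(\varphi_0(r))$ everywhere. So when $R\ge n/2$, the solution is $O(e^{-n/5})$ near the cell in a fixed negative Sobolev norm. The left side of (3.3) is then $O(2^{Ck_+}e^{-n/5})$. This suffices if $\gamma_1$ is small.

*High frequencies: $k\ge\gamma_1n$.* Let $\tilde\phi$ solve $(\partial_t^2-\Delta-\frac14)\tilde\phi=0$ with the same data. Up to time $n+1$, the spectral theorem and Duhamel's formula give
$$\tilde\phi=O(n)\ \text{in }\mathcal H^\nu,\qquad\phi-\tilde\phi=O(n^2)\ \text{in }\mathcal H^{\nu+1}.$$
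By conformal covariance, $e^{t/2}\tilde\phi$ solves the flat wave equation in $X=-e^{-t}\hat x$.

Up to translation, the chart of $c$ is $e^n\Lambda X$, where the Lorentz transformation $\Lambda$ takes $\hat x_\alpha$ to $(1,0,0)$. Choose a unit vector $\mathbf e$ Lorentz-orthogonal to these two vectors. Then both $\mathbf e$ and $\Lambda\mathbf e$ are spatial.

The function $\phi'=e^{-t/2}\partial_{\mathbf e}(e^{t/2}\tilde\phi)$ solves the same equation as $\tilde\phi$. Its data are $O(1)$ in $\mathcal H^{\nu-1}$, so it remains $O(n)$ in that space. Let $\partial'$ be the derivative in the direction $\Lambda\mathbf e$ in the chart of $c$. Then
$$\partial'\phi=e^{-n}\phi'-\tfrac12(\partial't)\tilde\phi+\partial'(\phi-\tilde\phi).$$
On the flat slices of that chart, the first term is $O(ne^{-n})$ in $\mathcal H^{\nu-1}$. The other two are $O(n^2)$ in $\mathcal H^\nu$.

Let $g$ be $2^{\nu k}P_k\partial(\theta_c\phi)$ or $2^{\nu k}P_k\Box(\theta_c\phi)$ on such a slice. We have shown that
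$$\|g\|_2\lesssim1,\qquad2^{-k}\|\partial'g\|_2\lesssim\vartheta:=n^2(e^{-n}+2^{-k}).$$
Hölder's inequality in $\omega$ gives
$$|g|_{3/2}\lesssim\vartheta\,\big\|(|\omega\cdot\Lambda\mathbf e|+\vartheta)^{-1}\big\|_{L^6_\omega}\lesssim\vartheta^{1/6}.$$
So the left side of (3.3) is $O(\vartheta^{\eta/6})$. This proves (3.3).

For general data of unit weighted norm, the part outside $B(x',\gamma_0n)$ has exponentially small norm, and (3.2) applies. Split the rest into $O(e^{\gamma_0n})$ unit balls. The second term of (3.3) contributes $O(e^{-\gamma_0n/2})$ by Cauchy–Schwarz.

Because of the weight, the norms of the pieces are bounded in $\ell^p$ for some $p<2$. The numbers $(1+R)^3e^{-R/2}$ are bounded in $\ell^{p'}$. So the first term contributes $O(n^{-3/2})$. ∎

**Proposition 3.3.** *Let $L\phi=0$, $b_c=\|\theta_c\phi\|_{\mathcal Y_s}$ and $z_c=\|\theta_c\phi\|_{\mathcal Z_s}$. Uniformly in $s\geq0$,*
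$$\|b\|_{\ell^\infty\ell^2}+\|e^{-\varrho r_\alpha/2}b\|_{\ell^2\ell^2}+\|z\|_{\ell^2\ell^\infty}\lesssim\|\phi[0]\|_{\mathcal H_s}.$$

*Proof.* It suffices to bound the three corresponding quantities for a single $P_k(\theta_c\phi)$ by $2^{-\nu k}\|\phi[0]\|_{\mathcal H^\nu}$, for $\nu=\pm1$. Indeed, the part of the data with $\sqrt{-\Delta}\sim2^l$ then contributes with a factor $2^{-|k-l|}$, and Young's inequality applies.

The first two bounds follow from (3.2), boundedness of the flow, and Proposition 3.1.

For the third, begin with $W=0$. We use a $TT^*$ argument, as in [AP]. Choose one cell $c_j$ for each $j>50$, and a functional $\lambda_j$ of norm one on $\mathcal Z$. Represent
$$\phi\mapsto2^{\nu k}\lambda_j(P_k(\theta_{c_j}\phi))$$
as $\langle\phi,g_j\rangle$ in the conserved $\mathcal H^\nu$ inner product, where $g_j$ is a solution.

By (3.2), this functional depends only on $\phi[t_j]$ near $c_j$. Thus $g_j[t_j]$ is obtained by applying $(-\Delta)^{-1-\nu}$ and $(-\Delta)^{-\nu}$ to distributions supported near $c_j$. These integer powers preserve small exponential weights, because conjugation by such a weight is a small perturbation of the invertible operator $-\Delta$.

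Lemma 3.2 now gives $|\langle g_j,g_{j'}\rangle|\lesssim\langle j-j'\rangle^{-3/2}$ for $j\ge j'$, and hence for all $j,j'$ by symmetry. Schur's test gives $\sum_j|\langle\phi,g_j\rangle|^2\lesssim\|\phi[0]\|_{\mathcal H^\nu}^2$, as required. Any bounded range of $j$ is covered by (3.2).

For general $W$, use Duhamel's formula. By Proposition 3.1,
$$\|e^{\varrho r/2}W\phi\|_{L^2_tH^\nu}\lesssim\|\phi[0]\|_{\mathcal H^\nu}.$$
Source times before $t_j-1$ are handled by Lemma 3.2 and Young's inequality.

The remaining part $\phi^\sharp$ solves $(\partial_t^2-\Delta)\phi^\sharp=-W\phi$ with zero data at $t_j-1$. Near the cell, the pair $(e^{\varrho r_\alpha}\phi^\sharp,\phi)$ solves a homogeneous wave system with uniformly bounded coefficients. So $\phi^\sharp$ obeys the bound (3.2) with an extra factor $e^{-\varrho r_\alpha}$. This is square summable by Proposition 3.1. ∎

### 3.4 Sources

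Let $\Gamma$ be a truncated cone in a chart, or its intersection with $\{t\le T\}$. Then
$$\|h\|_{S_s(\Gamma)}\lesssim\|h[\text{base of }\Gamma]\|_{\mathcal H_s}+\|Lh\|_{N_s(\Gamma)}. \tag{3.4}$$
To see this, divide by the conformal factor and extend the data and source with compact support, using (2.4). Solve the flat equation by (F1). The lower order terms of $L$, applied to this solution, lie in $L^\infty H^{\pm\sigma}$. Remove them by the classical energy estimate and (F1), (F2). Finite propagation speed identifies the result with $h$ on $\Gamma$.

The next lemma passes between charts without using any Lorentz invariance of $S$ or $N$. Write $c'\sim c$ if the centers of the two cells are within $1000\ell$.

**Lemma 3.4.** *Let $F$ be supported in $\operatorname{supp}\chi_c$, with $\|F\|_{N_s}\le1$. Let $v$ be the retarded solution of $Lv=F$. Then*
$$\|v[t_j+3\ell]\|_{\mathcal H_s}\lesssim1,\qquad\int\|(\theta_{c'}v)[X^0=\tau]\|_{\mathcal H_s}^2\,d\tau\lesssim1\quad(c'\sim c),$$
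*where the second norm is taken in the chart of $c'$.*

*Proof.* By (3.4), $v$ is bounded in $S_s$, in the chart of $c$, on a region containing all the sets in question. The two bounds in the second part of (F1) imply, for $\nu=\pm\sigma$,
$$\|v\|_{H^{1+\nu}_{\rm loc}(\mathcal M)}+\|Lv\|_{H^{\nu-3/4}_{\rm loc}(\mathcal M)}\lesssim2^{\nu s}.$$
For the second norm we used $\|\Pi_d\Box v_k\|_{L^2}\lesssim2^{d/2}\|v_k\|_S$. These spacetime Sobolev norms are independent of coordinates.

Take any spacelike foliation, with dual variables $(\xi_0,\xi)$. In a region $|\xi_0|\gg|\xi|$ the operator $L$ is elliptic. There $\partial v$ is microlocally in $H^{\nu+1/4}\subset L^2_\tau H^\nu_x$. In the complementary region the norms $H^\nu$ and $L^2_\tau H^\nu_x$ are equivalent. So $\partial v$ is locally $O(2^{\nu s})$ in $L^2_\tau H^\nu_x$. This proves the second bound.

For the first, use the foliation by $t$ on $[t_j+3\ell,t_j+4\ell]$, where $Lv=0$, and boundedness of the flow. ∎

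## 4. The a priori estimate

Let $u^s$, $0\le s<\bar s$, be a piecewise $C^1$ path of regular wave maps on $[0,T]\times\mathbb H^2$, with $u^0=Q$. Define frames by parallel transport along the path:
$$G(0)=G^Q,\qquad G^{-1}\partial_sG=w(s)\in\mathfrak p .$$
Write $L_s=L_{u^s}$. Then $L_sw(s)=0$.

**Proposition 4.1.** *There is $\varepsilon_0(Q)>0$ with the following property. Suppose that*
$$\int_0^{\bar s}\|w(s)[0]\|_{\mathcal H_s}^2\,ds\le\varepsilon_0^2. \tag{4.1}$$
*Let $s<\bar s$, $L_sh=0$ and $h[\cdot]\in C([0,T];\mathcal H^1)$. Put $I_n=([n,n+1]\cap[0,T])\times\mathbb H^2$. Then*
$$\sum_n\|h\|_{L^\infty(I_n)}^2+\sup_n\|h\|_{H^1(I_n)}^2\lesssim\|h[0]\|_{\mathcal H_s}^2, \tag{4.2}$$
*with a constant depending only on $Q$.*

*If the wave maps exist for all $t\ge0$, there is a solution of $Lh_+=0$ with $\|h_+[0]\|_{\mathcal H_s}\lesssim\|h[0]\|_{\mathcal H_s}$ and $\|h-h_+\|_{H^1(I_n)}\to0$.*

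*Proof.* **Step 1: structure of the equation.** We have
$$\partial_s\Omega=dw+[\Omega,w],\qquad\text{that is,}\qquad\partial_s\psi=Dw,\quad\partial_sA=[\psi,w]. \tag{4.3}$$
Using $D^\mu\psi_\mu=0$, we find
$$-(\partial_sL_s)h=2[[\psi^\mu,w],D_\mu h]+[[\psi^\mu,D_\mu w],h]+[[D^\mu w,h],\psi_\mu]+[[\psi^\mu,h],D_\mu w].$$
If $L_sh=0$, then
$$Lh=F[h]:=-\int_0^s(\partial_{s'}L_{s'})h\,ds' .$$
The integrand consists of terms $w\,\Omega^\mu\partial_\mu h$, $h\,\Omega^\mu\partial_\mu w$ and $h\,w\,\Omega^\mu\Omega_\mu$, with $w$ and $\Omega$ evaluated at $s'$.

Let $\mathcal R$ be the propagator of $\partial_s\mathcal R=-\operatorname{ad}w(s)\,\mathcal R$. Then
$$\Omega(s')=\mathcal R(s',0)\Omega^Q+\int_0^{s'}\mathcal R(s',s_1)\,dw(s_1)\,ds_1 .$$
So in each chart $F[h]$ is an integral of the forms (2.5), multiplied by smooth functions and by entries of $\mathcal R(s',s_1)$ and $\mathcal R(s',s_2)$.

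The terms containing $\Omega^Q$ have the same form. To see this, write $\Omega^Q=\Omega^Q_\mu\,d(\theta_cX^\mu)$ and give $\theta_cX^\mu$ the center $0$. These terms carry a smooth coefficient of size $e^{-\varrho r_\alpha}$.

Suppose that $\int_0^s\|w(s')\|^2_{S_{s'}(\Gamma)}ds'\lesssim1$. By (2.4), the Dyson series and Cauchy–Schwarz, the entries of $\mathcal R$ act on $N_s(\Gamma)$ with norm $O(\exp(C\sqrt{s'-s_1}))$. This is absorbed by the exponential gain in Lemma 2.2.

**Step 2: the quantities to be estimated.** Consider only cells whose support meets $\{0\le t\le T\}$. Let $n_c$ be the infimum of $\|F_c\|_{N_s}$ over all $F_c$ that are supported in $\operatorname{supp}\chi_c\cap\{t\ge0\}$ and equal $\chi_cF[h]$ for $0\le t\le T$.

Solve the equation for $L$ with data $h[0]$, keeping only the sources $\chi_{c'}F[h]$ with $j'\le j-300$. After these sources end, the result is a homogeneous solution. Call that homogeneous solution $v_j$. By Lemma 3.4 and bounded overlap of supports,
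$$\|v_0[0]\|_{\mathcal H_s}+\sum_j\|(v_{j+1}-v_j)[0]\|_{\mathcal H_s}\lesssim e(h):=\|h[0]\|_{\mathcal H_s}+\|n\|_{\ell^1\ell^2}. \tag{4.4}$$
Put
$$b_c=\|\theta_cv_j\|_{\mathcal Y_s},\qquad z_c=\|\theta_cv_j\|_{\mathcal Z_s},\qquad\bar n_c=\sum_{c'\sim c}n_{c'} .$$
Apply Proposition 3.3 to each increment in (4.4). This gives
$$\|b\|_{\ell^\infty\ell^2}+\|e^{-\varrho r_\alpha/2}b\|_{\ell^2\ell^2}+\|z\|_{\ell^2\ell^\infty}+\|\bar n\|_{\ell^1\ell^2}\lesssim e(h). \tag{4.5}$$

Each of these quantities is also defined for $h=w(s')$, with center $s'$. A bold letter denotes its $L^2(ds')$ norm over $[0,s]$, for a fixed cell. By Minkowski's inequality, (4.5) also holds for bold letters, with right side
$$\mathcal E(s):=\varepsilon_0+\|\mathbf n\|_{\ell^1\ell^2}.$$
Since $T<\infty$ and $F[h]\in H^1([0,T]\times\mathbb H^2)$, all these quantities are finite. Moreover $\mathcal E$ is continuous and $\mathcal E(0)=\varepsilon_0$. We assume $\mathcal E(s)\le3\varepsilon_0$ and improve this bound.

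**Step 3: one cell.** Let $\Gamma=\Gamma_c(\tau)\cap\{t\le T\}$. Let $d$ be the $\mathcal H_s$ norm of the data of $h-v_j$ on the base of $\Gamma$. For $j\le50$ it vanishes.

For $j>50$, the function $h-v_j$ is, on $\Gamma$, a sum of retarded solutions with sources in cells $c'\sim c$. Lemma 3.4 bounds $d$ by $C\bar n_c$ in $L^2(d\tau)$, and likewise for $\mathbf d$. By Chebyshev's inequality we can fix $\tau$ so that
$$d\lesssim\bar n_c,\qquad\mathbf d\lesssim\bar{\mathbf n}_c. \tag{4.6}$$

Put $y=\|F[h]\|_{N_s(\Gamma)}$ and $\beta=b+d$. Then $\boldsymbol\beta\lesssim\varepsilon_0$. Also $n_c\lesssim y$, by (2.4) and (F2). By (3.4),
$$\|h-v_j\|_{S_s(\Gamma)}\lesssim d+y,\qquad\|h\|_{S_s(\Gamma)}\lesssim\beta+y. \tag{4.7}$$

As long as $\mathbf y\le1$, Step 1 and Lemma 2.2(i) give $y\lesssim(\boldsymbol\beta+\mathbf y)(\beta+y)$. Applying this to $w(s')$ gives $\mathbf y\lesssim(\boldsymbol\beta+\mathbf y)^2$. By continuity in the upper limit of integration, $\mathbf y\le\boldsymbol\beta$. It follows that $y\le\beta$.

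Now split each explicit factor $w$ or $h$ in (2.5) into its linear part $v_j$ and the remainder. There are three kinds of terms:

- Terms with only linear parts are estimated by Lemma 2.2(ii).
- Terms with a remainder are estimated by Lemma 2.2(i) and (4.7).
- Terms containing $\Omega^Q$ are estimated by Lemma 2.2(i), without splitting.

Use Cauchy–Schwarz in $s_2$ and Schur's test in $(s_1,s')$. The result is
$$y\lesssim\mathbf z^2\beta+\mathbf z\boldsymbol\beta z+\boldsymbol\beta(\mathbf d+\mathbf y)\beta+\boldsymbol\beta^2(d+y)+e^{-\varrho r_\alpha}\boldsymbol\beta\beta .$$
Apply this to $w(s')$, take the $L^2(ds')$ norm, and absorb the terms containing $\mathbf y$. Then substitute back. We obtain
$$\mathbf y\lesssim\mathbf z^2\boldsymbol\beta+\boldsymbol\beta^2\mathbf d+e^{-\varrho r_\alpha}\boldsymbol\beta^2,$$
$$y\lesssim\mathbf z^2\beta+\mathbf z\boldsymbol\beta z+\boldsymbol\beta\mathbf d\beta+\boldsymbol\beta^2d+e^{-\varrho r_\alpha}\boldsymbol\beta\beta .$$

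**Step 4: summation.** Each term on the right contains two factors in $\ell^2\ell^\infty$, or one in $\ell^1\ell^2$, or two weighted factors in $\ell^2\ell^2$. By (4.5), (4.6) and Hölder's inequality,
$$\|\mathbf y\|_{\ell^1\ell^2}\lesssim\mathcal E^2,\qquad\|y\|_{\ell^1\ell^2}\lesssim\mathcal E\,e(h).$$
The first bound gives $\mathcal E\le\varepsilon_0+C\mathcal E^2\le2\varepsilon_0$, which closes the bootstrap. The second gives $e(h)\lesssim\|h[0]\|_{\mathcal H_s}$.

By (4.7), the local $L^\infty$ and $H^1$ norms of $h-v_j$ are $O(e(h))$ in $\ell^1\ell^2$. By (2.1), $\|\theta_cv_j\|_{L^\infty}\lesssim z_c$. Together with (4.5) this proves (4.2).

For $t_j\le T$, the function $v_j$ does not depend on $T$. In the global case, (4.4) lets us take $h_+=\lim_jv_j$. ∎

## 5. A path of initial data

We use the inequality $\|g\|_{L^p}\lesssim\sqrt p\,\|\nabla g\|_{L^2}$ on $\mathbb H^2$, for $p\ge2$. Summing the power series gives
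$$\|\sinh g\|_{L^2\cap L^4}\le C_R\|\nabla g\|_{L^2}\qquad\text{if }\|\nabla g\|_{L^2}\le R. \tag{5.1}$$

**Lemma 5.1.** *Always $E_Q\ge0$. If $E_Q\le1$ and $U=e^f\cdot o$, then $\|d_xU\|_2+\|\partial_tu\|_2\lesssim E_Q^{1/2}$.*

*Proof.* Put $\rho=|f|$ and $\kappa=\rho/\sinh\rho$. Use the frame $G^Qe^f$. Split the spatial components of $\psi$ into parts parallel and perpendicular to $f$, and write $a=(\psi^Q)^\perp$, $b=\psi^\perp$. Then
$$\psi^\parallel=(Df)^\parallel+(\psi^Q)^\parallel,\qquad b=\kappa^{-1}(Df)^\perp+a\cosh\rho. \tag{5.2}$$
The spatial part of the integrand of $2E_Q$ is therefore
$$|\nabla\rho|^2+|b-\kappa a|^2+(2\rho\coth\rho-1-\kappa^2)|a|^2 .$$
The last coefficient is at least $1-\kappa^2\ge(1-\kappa)^2$. So this expression is at least $|\nabla\rho|^2+\frac12|b-a|^2$.

Also (5.2) gives $|d_xU|\le|\nabla\rho|+|b-a|+C\sinh\rho$. Now apply (5.1). ∎

**Lemma 5.2.** *Regular data with $E_Q\le\varepsilon^2\ll1$ are the endpoint of a path of regular data, $0\le s\le s_*<\infty$, starting at $(Q,0)$. The path is continuous, and piecewise $C^1$ for $s<s_*$. It satisfies*
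$$\int_0^{s_*}\|w(s)[0]\|_{\mathcal H_s}^2\,ds\lesssim\varepsilon^2 .$$
*At $t=0$, both $(G^Q)^{-1}G-1$ and $A_t$ stay bounded in $H^2$, with bounds depending on the data.*

*Proof.* **The positions.** Let $U(\mu)$ be the harmonic map heat flow starting from $U$. Put $\xi=\partial_\mu U$ and $\lambda=\min(\mu^{1/2},1)$. We use the standard Bochner inequalities for a negatively curved target (see [LT]):
$$(\partial_\mu-\Delta)|dU|\le|dU|,\qquad(\partial_\mu-\Delta)|\xi|\le0,\qquad(\partial_\mu-\Delta)\operatorname{dist}(U,o)\le0 .$$
They show that the flow is global and converges exponentially to $o$. In normal coordinates it lies in $C_\mu H^3\cap L^2_{\rm loc}H^4$.

The energy identity and Lemma 5.1 give $\|dU(\mu)\|_2^2+\int\|\xi\|_2^2\,d\mu\lesssim\varepsilon^2$. The mean value inequality and interior parabolic regularity then give $|D^kdU|\lesssim\lambda^{-1-k}$.

Apply the same interior estimates to the linearized heat equation solved by $\xi$, and use the spectral gap. For $2\le p\le\infty$ this gives
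$$\|D^k\xi(\mu)\|_p\lesssim\lambda^{2/p-1-k}e^{-\mu/20}\|\xi(\mu/2)\|_2 . \tag{5.3}$$
Since $\|\xi\|_2$ decreases, we also have $\|\xi(\mu/2)\|_2\lesssim\lambda^{-1}$.

Let $g(\mu)$ be the frame of $U(\mu)$ that is parallel in $\mu$ and tends to $1$ at infinity. Its connection form is $A^U=-\int_\mu^\infty[dU,\xi]\,d\mu'$. Hence $|A^U|\lesssim\lambda^{-1}$ and $|\nabla A^U|\lesssim\lambda^{-2}$. So in this frame (5.3) holds for ordinary derivatives of order at most two. Also $\xi\in L^2([0,1];H^2)$, and $g-1$ is continuous in $H^2$ up to $\mu=0$.

Set $\mu(s)=(4^s-1)^{-1}$, so that $\lambda\approx2^{-s}$. Take the positions $G^QU(\mu(s))$. Their parallel frame is $G=G^Qg$, and $w=\mu'\xi$.

Put $c(s)=|\mu'|^{1/2}\|\xi(\mu/2)\|_2$. Then $c\lesssim1$ and $\int c^2ds\lesssim\varepsilon^2$. By (5.3),
$$\|\nabla^kw(s)\|_p\lesssim2^{(k-2/p)s}c(s),\qquad k\le2. \tag{5.4}$$
By interpolation, $\|w\|_{H^{1+\nu}}\lesssim2^{\nu s}c(s)$ for $\nu=\pm\sigma$.

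**The velocities.** Let $\zeta\in H^2$ represent the given velocity in the frame $G^Qg(0)$. Prescribe $\psi_t(s)=e^{\mu(s)\Delta}\zeta$. By (4.3),
$$\partial_tw=\partial_s\psi_t-[A_t,w],\qquad A_t(s)=\int_0^s[\psi_t,w]\,ds'.$$
The spectral theorem gives
$$\int2^{-2\nu s}\|\partial_s\psi_t\|_{H^\nu}^2\,ds\lesssim\|\zeta\|_2^2\lesssim\varepsilon^2 .$$
Since $\|\nabla^k\psi_t\|_\infty\lesssim2^{(k+1)s}$, (5.4) yields
$$\|A_t\|_4\lesssim2^{s/2},\qquad\|A_t\|_\infty\lesssim2^s,\qquad\|\nabla A_t\|_\infty\lesssim4^s .$$
So $[A_t,w]$ is $O(2^sc)$ in $H^1$, and $O(2^{-s/2}c)$ in $L^{4/3}\subset H^{-1/2}$. By interpolation it is $O(2^{\nu s}c)$ in $H^\nu$.

**Reaching the data at finite $s$.** For large $s_0$, modify $\mu$ on $[s_0,s_0+1]$ so that it decreases linearly to zero. Put $s_*=s_0+1$.

As functions of $\mu\in[0,1]$, we have $\xi\in L^2H^2$, $\partial_\mu\psi_t\in L^2H^1$ and $A_t\in L^\infty H^2$. So the last interval contributes at most
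$$C(\text{data})\,2^{2\sigma s_0}\mu(s_0)$$
to the integral. This tends to zero as $s_0\to\infty$. ∎

## 6. Proof of Theorem 1

By time reversal it suffices to consider $t\ge0$. Take the path of Lemma 5.2, with $\varepsilon$ so small that (4.1) holds.

**Global existence.** Fix $T$. Let $\bar s\le s_*$ be maximal such that $u^s$ exists on $[0,T]$ for all $s<\bar s$. By local well-posedness, $\bar s>0$. We bound these solutions uniformly.

First,
$$\operatorname{dist}(u^s,Q)\le\int_0^s|w(s')|\,ds', \tag{6.1}$$
which is bounded by (4.2), since $s_*<\infty$.

Next fix $(t',x')\in[0,T]\times\mathbb H^2$. Let $Y$ be $\partial_t$, or the generator of unit speed translation along a geodesic through $x'$. Since $Y$ is a Killing field, $\psi(Y)$ solves $L_sh=0$.

Multiply its data by a cutoff equal to one on $B(x',T+1)$. By Lemma 5.2, the resulting data are bounded in $\mathcal H^1$, uniformly in $s$ and $x'$. Finite propagation speed and (4.2) bound $|du^s(Y)(t',x')|$. These fields $Y$ include an orthonormal basis at $(t',x')$, so $du^s$ is uniformly bounded.

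Thus the solutions are uniformly bounded in $\mathcal H^2$ on $[0,T]$. By continuity of the data and local well-posedness, $u^{\bar s}$ exists on $[0,T]$, and so do all nearby solutions. Hence $\bar s=s_*$. Since $T$ was arbitrary, every $u^s$ is global, including $u=u^{s_*}$.

**Uniform convergence.** We have $\int_0^{s_*}\|w(s)[0]\|_{\mathcal H_s}ds<\infty$. So (1.3) follows from (6.1), (4.2) and Minkowski's inequality.

**Scattering.** Let $f_+=\int_0^{s_*}w(s)_+\,ds$, with $w(s)_+$ given by Proposition 4.1.

The function $g=(G^Q)^{-1}G$ solves $\partial_sg=gw$ with $g(0)=1$, and $e^f\cdot o=g(s_*)\cdot o$. Hence, wherever $\int|w|\,ds\le1$,
$$\Big|\partial^k\Big(f-\int w\,ds\Big)\Big|\lesssim\int|w|\,ds\int|\partial^kw|\,ds,\qquad k=0,1 .$$
By Proposition 4.1 and dominated convergence,
$$\|f-f_+\|_{H^1([t,t+1]\times\mathbb H^2)}\to0. \tag{6.2}$$

It remains to remove the time average. Equip $\mathcal H^0$ with the norm $\|f[t]\|^2=\|\partial_tf\|_2^2+\langle Hf,f\rangle$, which the flow of $L$ conserves. Expanding (5.2) gives
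$$2E_Q=(1+O(\|f(t)\|_\infty))\,\|f[t]\|^2 .$$
So $\|f[t]\|^2\to2E_Q$. By (6.2), this limit equals $\|f_+[0]\|^2$.

Let $Lv=0$ with $v[0]\in\mathcal H^2$. Then $\partial_tv$ is bounded in $L^2\cap L^\infty$. By (1.2),
$$\frac d{dt}\langle f[t],v[t]\rangle=\int\mathcal N\cdot\partial_tv\to0 .$$
Together with (6.2), this gives $\langle f[t],v[t]\rangle\to\langle f_+[0],v[0]\rangle$. By density the same holds for $v=f_+$. Expanding the square, we conclude that $\|f[t]-f_+[t]\|\to0$. ∎

## 7. Proof of Theorem 2

The mechanism is that of Coleman's Q-balls [C]: a conserved charge that is large compared with the energy prevents dispersion. Here the spectral gap of $\mathbb H^2$ plays the role of the mass.

**(a)** Let $\Sigma$ be the totally geodesic subspace containing the image of $Q$. In Fermi coordinates about $\Sigma$, the target metric is
$$d\rho^2+\sinh^2\!\rho\,d\vartheta^2+\cosh^2\!\rho\;g_\Sigma .$$
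The field $K=\partial_\vartheta$ is Killing, and $|K|=\sinh\rho$. For compactly supported perturbations, the charge
$$J=\int\langle\partial_tu,K(u)\rangle$$
is conserved.

Let $\varphi\geq0$ be a translate of a fixed smooth bump function equal to one on a unit ball. For large $a$, let $u(0)$ have coordinates $(a\varphi,0,Q)$, and put
$$\partial_tu(0)=\frac{a\,K(u(0))}{\|\sinh a\varphi\|_2}.$$
By (1.1), we can place the bump so far out that $\int\sinh^2(a\varphi)|dQ|^2\le1$. Then
$$E_Q\lesssim a^2,\qquad J=a\|\sinh a\varphi\|_2\gtrsim ae^a .$$

Let $\pi$ be the nearest point projection to $\Sigma$. Then $|d_xu|^2\ge|\nabla\rho|^2+|d_x(\pi u)|^2$. The relative energy of $(\pi u,0)$ is nonnegative by Lemma 5.1. So at every time
$$\|\partial_tu\|_2^2+\|\nabla\rho\|_2^2\le2E_Q\lesssim a^2 .$$
The spectral gap and the bound $J\le\|\partial_tu\|_2\|\sinh\rho\|_2$ now give
$$\|\rho(t)\|_2\lesssim a,\qquad\|\sinh\rho(t)\|_2\gtrsim e^a. \tag{7.1}$$
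Since $\sinh x/x$ is increasing, (7.1) forces $\|\rho(t)\|_\infty\ge M$ once $a$ is large.

Also $\sinh^2x\le x^2+x^2\sinh^2x$, so
$$\|\sinh\rho\|_2^2\le\|\rho\|_2^2+\|\rho\|_4^2\,\|\sinh\rho\|_4^2 .$$
By (7.1) and (5.1), $\|\rho(t)\|_4\ge c>0$. Both lower bounds pass to $f$, because $|f|\ge\rho$.

Finally, finite energy solutions of $Lv=0$ tend to zero in $L^4$, by Proposition 3.3, (2.1) and density. The same holds for free waves. So this solution cannot scatter.

**(b)** Let $Q=o$, and let $e_1,e_2\in\mathfrak p$ be orthonormal. The map
$$u=\exp_o\big(\rho(x)(e_1\cos\omega t+e_2\sin\omega t)\big)$$
is a wave map if
$$-\Delta\rho=\omega^2\sinh\rho\cosh\rho .$$
This is the Euler–Lagrange equation of
$$\int|\nabla\rho|^2-\omega^2\rho^2-\omega^2\Phi(\rho),\qquad\Phi(\rho)=\sinh^2\rho-\rho^2 .$$

For $\omega<1/2$ the quadratic part is equivalent to the squared $H^1$ norm. Moreover $\Phi(\rho)=O(\rho^4)$ near zero, and $\rho\Phi'(\rho)\ge4\Phi(\rho)>0$ for $\rho\neq0$.

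Radial $H^1$ functions satisfy $|\rho|\lesssim e^{-r/2}\|\rho\|_{H^1}$ for $r\ge1$. So they embed compactly in $L^4$. We also have
$$|\Phi'(\rho_1)-\Phi'(\rho_2)|\lesssim|\rho_1-\rho_2|\,(\sinh2|\rho_1|+\sinh2|\rho_2|).$$
By (5.1), $\Phi'$ is therefore a compact map from radial $H^1$ to $L^2$, and the Palais–Smale condition holds.

The mountain pass theorem [AR] gives a nonzero radial solution. By elliptic regularity it is smooth and lies in $H^3$. ∎

## References

- [AP] J.-P. Anker, V. Pierfelice, *Wave and Klein–Gordon equations on hyperbolic spaces*, Anal. PDE 7 (2014).
- [AR] A. Ambrosetti, P. Rabinowitz, *Dual variational methods in critical point theory and applications*, J. Funct. Anal. 14 (1973).
- [C] S. Coleman, *Q-balls*, Nuclear Phys. B 262 (1985).
- [CV] F. Cardoso, G. Vodev, *Uniform estimates of the resolvent of the Laplace–Beltrami operator on infinite volume Riemannian manifolds II*, Ann. Henri Poincaré 3 (2002).
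- [D] K. Datchev, *Quantitative limiting absorption principle in the semiclassical limit*, Geom. Funct. Anal. 24 (2014).
- [GJT] C. Gavrus, C. Jao, D. Tataru, *Wave maps on (1+2)-dimensional curved spacetimes*, arXiv:1810.05632.
- [He] S. Helgason, *Groups and Geometric Analysis*, Academic Press, 1984.
- [K] T. Kato, *Wave operators and similarity for some non-selfadjoint operators*, Math. Ann. 162 (1966).
- [L1] Z. Li, *Asymptotic stability of large energy harmonic maps under the wave map from 2D hyperbolic spaces to 2D hyperbolic spaces*, arXiv:1707.01362.
- [L2] Z. Li, *On global dynamics of Schrödinger map flows on hyperbolic planes near harmonic maps*, arXiv:2008.06707.
- [LMZ] Z. Li, X. Ma, L. Zhao, *Asymptotic stability of harmonic maps between 2D hyperbolic spaces under the wave map equation. II. Small energy case*, arXiv:1703.05207.
- [LOS1] A. Lawrie, S.-J. Oh, S. Shahshahani, *Stability of stationary equivariant wave maps from the hyperbolic plane*, arXiv:1402.5981.
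- [LOS2] A. Lawrie, S.-J. Oh, S. Shahshahani, *Equivariant wave maps on the hyperbolic plane with large energy*, arXiv:1505.03728.
- [LOS3] A. Lawrie, S.-J. Oh, S. Shahshahani, *The Cauchy problem for wave maps on hyperbolic space in dimensions $d\ge4$*, arXiv:1510.04296.
- [LT] P. Li, L.-F. Tam, *The heat equation and harmonic maps of complete manifolds*, Invent. Math. 105 (1991).
- [ST] J. Sterbenz, D. Tataru, *Energy dispersed large data wave maps in 2+1 dimensions*, Comm. Math. Phys. 298 (2010); arXiv:0906.3384.
- [T1] T. Tao, *Global regularity of wave maps II. Small energy in two dimensions*, Comm. Math. Phys. 224 (2001); arXiv:math/0011173.
- [T2] T. Tao, *Geometric renormalization of large energy wave maps*, arXiv:math/0411354.
- [Ta1] D. Tataru, *On global existence and scattering for the wave maps equation*, Amer. J. Math. 123 (2001).
- [Ta2] D. Tataru, *Rough solutions for the wave maps equation*, Amer. J. Math. 127 (2005).
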